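\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\LL}{{\cal L}}
\newcommand{\OO}{{\cal O}}
\renewcommand{\d}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newcommand{\Op}{\mathop{\mathrm{Op}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\proof}{{\noindent \bf Proof:\ }}
\def\QED{\mbox{}\hfill$\Box$}

\begin{document}

\title{Spectral instability of elliptical vortices\\
at large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
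\maketitle

\begin{abstract}
We study the three-dimensional Navier-Stokes equations linearized at a planar periodic flow, in the limit where the viscosity $\nu$ tends to zero. We assume that the stream function is a real-analytic Morse function, and that near one of its extrema the streamlines are approximately ellipses which are not circles. We prove that the linearized operator then has at least $c/\nu$ unstable eigenvalues, with real parts above any given number smaller than the growth rate of the elliptical instability predicted by Bayly and Pierrehumbert. The eccentricity is arbitrary and no symmetry is required, so that a generic two-dimensional flow is unstable in three dimensions at all sufficiently large Reynolds numbers. Short-wave expansions only locate the pseudospectrum of this highly non-self-adjoint operator. We reach the spectrum through a semiclassical trace formula, whose singularities come from the streamlines on which the period of rotation is stationary.
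\end{abstract}

\section{Introduction}\label{intro}

The operators obtained by linearizing the Navier-Stokes equations at a steady flow are very far from self-adjoint when the viscosity is small. By following localized wave packets, one can usually estimate their resolvent and describe the solutions on bounded time intervals. It is much harder to locate their eigenvalues, which decide whether the flow is stable. Gallagher, Gallay and Nier \cite{GGN} investigated this discrepancy for the operator
\begin{equation}\label{model}
  H_\epsilon \,=\, -\partial_y^2 + y^2 + \frac{i}{\epsilon}f(y)~,
\end{equation}
a model for the linearization at an Oseen vortex in which $f$ stands for the angular velocity. They showed that the spectrum can lie much farther from the imaginary axis than resolvent estimates suggest. They also gave evidence that the eigenvalues are generated by the critical points of the potential. Resolvent and spectral bounds for the Oseen vortex itself were then obtained by Deng \cite{De} and by Li, Wei and Zhang \cite{LWZ}, and were applied to the nonlinear problem in \cite{Ga}. All these works deal with circular vortices and two-dimensional perturbations, and they conclude that fast rotation is stabilizing.

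In a real flow, a vortex is deformed by its neighbors and is exposed to three-dimensional perturbations. We prove here that the conclusion is then reversed. Let $\T^2 = \R^2/\Gamma$ be a flat torus, let $\T^3 = \T^2\times(\R/\ell\Z)$ for some $\ell>0$, and let $\psi:\T^2\to\R$ be a smooth function. The vector field $U = (-\partial_2\psi,\partial_1\psi,0)$ is a stationary solution of the Navier-Stokes equations on $\T^3$ with the force $U\cdot\nabla U-\nu\Delta U$. If $U$ solves the Euler equations, this force is $\OO(\nu)$ up to a gradient. The linearized operator is
\begin{equation}\label{Lnu}
  \LL_\nu u \,=\, \nu\Delta u-{\mathbb P}\,(U\cdot\nabla u+Au)~,
\end{equation}
where $A = A(x)$ is the $3\times3$ Jacobian matrix of $U$ and ${\mathbb P}$ is the Leray projection. It acts on divergence-free fields in $L^2(\T^3)$ and has compact resolvent. We denote by $\Sigma(\nu)$ the supremum of the real part of its spectrum, and by $N(\nu,s)$ the number of eigenvalues with $\Re\lambda>s$, counted with algebraic multiplicity. The same quantities for perturbations of the form $u(x)e^{ikx_3}$, where $x\in\T^2$ and $k\in(2\pi/\ell)\Z$, are denoted by $\Sigma_k(\nu)$ and $N_k(\nu,s)$.

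We first recall what wave packets predict. When $k$ is large, a packet with position $x$, wave vector $k\xi$ and amplitude $a$ obeys at leading order
\begin{equation}\label{wkb}
  \dot x = U(x)~,\qquad \dot\xi = -A(x)^{\top}\xi~,\qquad
  \dot a = b(x,\xi)a~,\qquad
  b = \Bigl(2\,\frac{\xi\otimes\xi}{|\xi|^2}-1\Bigr)A~,
\end{equation}
see \cite{FV,LH}. Here $\xi=(\zeta,1)$ with $\zeta\in\R^2$. In addition, viscosity damps the packet at the rate $\beta|\xi|^2$, where $\beta=\nu k^2$.

By a {\em cycle} we mean either a closed streamline of $U$ in $\T^2$ or a {\em center}, that is, a nondegenerate local extremum of $\psi$. Every cycle has a period $T$, which for a center is $2\pi(\det D^2\psi)^{-1/2}$. On a closed streamline we call {\em admissible} the wave vectors $\xi(t)=(\eta\nabla\psi(x(t)),1)$, $\eta\in\R$. At a center, all solutions of $\dot\xi=-A^\top\xi$ with $\xi_3=1$ are admissible. In both cases $\xi$ is $T$-periodic.

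Along \eqref{wkb}, the quantity $\xi\cdot a$ is conserved and $\tr b=-\frac{\D}{\D t}\log|\xi|^2$. The monodromy of the amplitude equation therefore acts as the identity on $\R^3/\xi^\perp$, and on $\xi^\perp$ as a real $2\times2$ matrix $M$ with $\det M=1$. If $\rho\ge1$ is the spectral radius of $M$, the predicted growth rate on the cycle $\gamma$ is
\begin{equation}\label{sigmadef}
  \sigma_\beta(\gamma) \,=\, \sup_{\xi\ {\rm admissible}}\
  \frac1T\Bigl(\log\rho-\beta\int_0^T|\xi(t)|^2\d t\Bigr)~,
  \qquad \beta\ge0~.
\end{equation}
We say that a center is {\em elliptical} if the Hessian $D^2\psi$ at this point is not a multiple of the identity.

\begin{lemma}\label{bayly}
If $\gamma$ is an elliptical center, then $\sigma_0(\gamma)>0$.
\end{lemma}

This is the {\em elliptical instability}. It was found for weakly strained vortices in \cite{MS,TW}, and Pierrehumbert \cite{Pi} and Bayly \cite{Ba1} put it forward as a universal mechanism by which planar flows become three-dimensional; see the survey \cite{Ke}. The rate $\sigma_0$ is computed numerically in \cite{Ba1}, and the viscous correction appears in \cite{LS}. For small eccentricity, $\sigma_0$ is asymptotic to $9/16$ times the strain rate \cite{Wa}. A short proof of Lemma~\ref{bayly}, valid for all eccentricities, is given in Appendix~\ref{appendix}.

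For the Euler equations, system \eqref{wkb} determines the essential spectral radius of the linearized group \cite{Vi}. For $\nu>0$ it only yields transient growth. Shvydkoy and Friedlander \cite{SF} proved that the eigenvalues of $\LL_\nu$ converge to those of the Euler operator to the right of the essential spectrum, but the rates \eqref{sigmadef} never lie in that region.

The phenomenon described in \cite{GGN} shows that the difficulty is real. Formally, near a streamline where the growth rate has a maximum $\sigma$, the operator $\LL_\nu$ reduces to one-dimensional operators of the form
\[
  \sigma+h^2\partial_y^2-y^2-if(y)~,\qquad h=1/k~,
\]
where $y$ labels the streamlines and $f$ is an integer or half-integer multiple of $2\pi/T$. This is \eqref{model} up to scaling. For $f(y)=y$ its eigenvalues are $\sigma-\frac14-(2n+1)h$, and they can all be negative although wave packets grow at the rate $\sigma$. Even when the local model is favorable, a quasimode does not guarantee an eigenvalue. Indeed the resolvent may be very large because of other parts of the flow, such as the saddle points, which often amplify short waves faster than the centers do.

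Unstable eigenvalues have been constructed for flows with a special structure. Examples are flows with uniform vorticity in elliptical containers \cite{GP}, axisymmetric columns with axial velocity \cite{AO}, and Taylor-Green vortices under planar perturbations \cite{CCDV}. For general non-circular vortices, unstable modes are known from formal expansions \cite{MS,TW,Ba2} and from numerical computations \cite{Pi,SJ}. To the best of our knowledge, their existence has not been proved. We shall work under the following assumptions.

\begin{hypothesis}\label{hyp}
The function $\psi\in C^\infty(\T^2,\R)$ satisfies:\\[1mm]
i) $\psi$ is a Morse function.\\[1mm]
ii) The period is nowhere flat: on each cycle, at least one derivative of $T$ of positive order is nonzero.
\end{hypothesis}

In ii) the period is regarded as a function of $\psi$ near a closed streamline, and of $|\psi-\psi(x_0)|^{1/2}$ near a center $x_0$. Every real-analytic Morse function satisfies Hypothesis~\ref{hyp}, see Section~\ref{streamlines}. Our main result is the following.

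\begin{theorem}\label{thm1}
Assume that $\psi$ satisfies Hypothesis~\ref{hyp} and has an elliptical center $\gamma$. For any $s\in(0,\sigma_0(\gamma))$, there exist $c>0$ and $\nu_0>0$ such that
\begin{equation}\label{main}
  N(\nu,s) \,\ge\, \frac{c}{\nu}~,\qquad\hbox{for all }\nu\in(0,\nu_0]~.
\end{equation}
In particular, $\liminf_{\nu\to0}\Sigma(\nu)\ge\sigma_0(\gamma)>0$.
\end{theorem}

Since $\psi$ always has a maximum, the assumptions hold on a subset of the real-analytic functions which is open and dense for the $C^2$ topology. Thus a generic planar flow is spectrally unstable in three dimensions at {\em all} large Reynolds numbers, whatever the height $\ell$ of the box. By \cite{FPS} it is also nonlinearly unstable in the energy norm. Moreover, the number of unstable directions grows at least like the Reynolds number, although the flow and the domain are fixed.

The theorem applies for instance to the rectangular Taylor-Green vortices $\psi=\sin(px_1)\sin(qx_2)$ with $0<p<q$. It also applies to the flows $\psi=\cos x_1+\delta\cos x_2$ with $0<\delta<1$ on $\R^2/(2\pi\Z)^2$. For planar perturbations with zero mean, the latter are globally attracting at every Reynolds number, see \cite{Ma}.

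Theorem~\ref{thm1} follows from a more precise statement, in which the critical points of the period play the role of the critical points of $f$ in \eqref{model}. We call a cycle {\em critical} if it is a center, or a closed streamline on which $\D T/\D\psi=0$.

\begin{theorem}\label{thm2}
Assume Hypothesis~\ref{hyp} and let $\beta_0>0$. If $0\le s<\sigma_{\beta_0}(\gamma)$ for some critical cycle $\gamma$, then
\begin{equation}\label{main2}
  \liminf_{k\to\infty,\ \nu k^2\to\beta_0}\ \frac{N_k(\nu,s)}{k} \,>\, 0~.
\end{equation}
\end{theorem}

Thus every short-wave instability of a critical cycle produces true eigenvalues, with at least the predicted growth rate.

The proof constructs no eigenfunction. We show that the trace of the semigroup in the sector $k$, divided by $k$, converges to an explicit measure $Z$ on the time axis, given by an integral over the closed streamlines. A bounded region of the complex plane contains only $\OO(k)$ eigenvalues. Hence, if \eqref{main2} fails, $Z$ grows at most like $e^{st}$ in a weak sense. This is not yet a contradiction, because the contributions of different streamlines can have opposite signs and may cancel. However, the noncritical streamlines contribute a smooth function, whereas a critical cycle creates a singularity at each multiple of its period. We select times at which these singularities cannot cancel, and we show that they are too strong.

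The idea of deducing lower bounds on the number of complex eigenvalues from singularities of a trace comes from the theory of resonances, see \cite{SZ,Sj}, and \cite{JZ} for Anosov flows. The representation of the linearized evolution as a transport operator composed with a pseudodifferential operator goes back to \cite{Vi,SF}.

Section~\ref{counting} contains the upper bound on the number of eigenvalues, and Section~\ref{trace} the trace formula. In Section~\ref{streamlines} we estimate the contribution of the noncritical streamlines, including those close to a separatrix. Both theorems are proved in Section~\ref{lower}. Two elementary computations are deferred to Appendix~\ref{appendix}.

\section{Counting estimates}\label{counting}

From now on we assume Hypothesis~\ref{hyp}. We set $h=1/k\le1$, and we keep $\beta=\nu k^2$ in a fixed compact subset of $(0,\infty)$. The constants $C,c>0$ may depend on this set and on $\psi$, but not on $h$. We write $K=\max|A(x)|$, and we denote by $\phi_t$ the flow of $U$ on $\T^2$.

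Let $\nabla_h=(h\partial_1,h\partial_2,i)$ and $\Delta_h=h^2\Delta-1$. The operator $\Pi_h=\nabla_h\Delta_h^{-1}\nabla_h\cdot$ is an orthogonal projection, with semiclassical symbol $\xi\otimes\xi/|\xi|^2$, where $\xi=(\zeta,1)$. On the whole space $L^2(\T^2,\C^3)$ we consider the operator
\begin{equation}\label{Lh}
  L_h \,=\, \beta\Delta_h-U\cdot\nabla+(2\Pi_h-1)A~,
\end{equation}
with domain $H^2$. It has compact resolvent and generates an analytic semigroup satisfying $\|e^{tL_h}\|\le e^{Kt}$. Since $U$ is divergence-free, we have
\[
  \nabla_h\cdot(U\cdot\nabla u) \,=\, U\cdot\nabla(\nabla_h\cdot u)+\nabla_h\cdot(Au)~.
\]
It follows that $\LL_\nu(ue^{ikx_3})=(L_hu)e^{ikx_3}$ whenever $\nabla_h\cdot u=0$, and that in general
\[
  \nabla_h\cdot L_hu \,=\, (\beta\Delta_h-U\cdot\nabla)\,\nabla_h\cdot u~.
\]
The scalar operator $\beta\Delta_h-U\cdot\nabla$ has its spectrum in $\{\Re\lambda\le-\beta\}$. Hence all generalized eigenfunctions of $L_h$ with $\Re\lambda>0$ satisfy $\nabla_h\cdot u=0$. If $\{\lambda_j\}$ are the eigenvalues of $L_h$, repeated according to multiplicity, we conclude that $N_k(\nu,s)=\#\{j\,;\,\Re\lambda_j>s\}$ for all $s\ge0$.

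Two properties of the flow will be used. First, the zeros of $U$ are nondegenerate, so that $|U|^{-1}\in L^1(\T^2)$. Second, the identity $\frac{\D}{\D t}U(\phi_tx)=(AU)(\phi_tx)$ gives, for $t\ge0$,
\[
  |U(\phi_tx)|\ge e^{-Kt}|U(x)|~,\qquad
  |U(\phi_tx)-U(x)|\le(e^{Kt}-1)|U(x)|~.
\]
Thus there exists $\tau_0>0$ such that
\begin{equation}\label{sep}
  \dist(\phi_tx,\phi_{t'}x) \,\ge\, \tfrac12\,|U(x)|\,|t-t'|~,
  \qquad x\in\T^2~,\quad t,t'\in[0,\tau_0]~.
\end{equation}

The diffusion alone would allow $\OO(h^{-2})$ eigenvalues in a bounded region. The transport term reduces this number to $\OO(h^{-1})$.

\begin{proposition}\label{count}
We have $\ \sum_j|\lambda_j-K-1|^{-3}\le C/h$.
\end{proposition}

\proof
Let $u\in H^2$ and $f=(K+1-L_h)u$. The real part of $\langle f,u\rangle$ gives $\|u\|\le\|f\|$ and $\|h\nabla u\|\le C\|f\|$. Hence $g=U\cdot\nabla u-\beta h^2\Delta u$ satisfies $\|g\|\le C\|f\|$. Integrating by parts we find $|\Re\langle U\cdot\nabla u,h^2\Delta u\rangle|\le K\|h\nabla u\|^2$. Expanding $\|g\|^2$, we obtain
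\begin{equation}\label{apriori}
  \|U\cdot\nabla u\|+\|h\nabla u\| \,\le\, C\|f\|~.
\end{equation}

Fix a smooth function $\varphi\ge0$ with unit integral, supported in a small disc around the origin, and let $\varphi_\delta=\delta^{-2}\varphi(\cdot/\delta)$. Given $R\ge1$, we set $\delta=h/R$, $\tau=\tau_0/R$, and
\[
  (Su)(x) \,=\, \frac1\tau\int_0^\tau(\varphi_\delta*u)(\phi_tx)\d t~.
\]
Since $\phi_t$ preserves area, \eqref{apriori} implies
\begin{equation}\label{approx}
  \|u-Su\| \,\le\, \tau\|U\cdot\nabla u\|+C\delta\|\nabla u\| \,\le\, CR^{-1}\|f\|~.
\end{equation}
The kernel $S(x,y)$ is nonnegative and $\int S(x,y)\d y=1$. By \eqref{sep}, the point $\phi_tx$ stays within distance $C\delta$ of $y$ during a time at most $C\delta/|U(x)|$. Thus $S(x,y)\le C(\delta\tau|U(x)|)^{-1}$, and
\[
  \iint S(x,y)^2\d x\d y \,\le\, \frac{C}{\delta\tau}\int_{\T^2}\frac{\D x}{|U(x)|}
  \,\le\, \frac{CR^2}{h}~.
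\]
Consequently $\|Su\|\le\frac12\|u\|$ on a closed subspace of codimension at most $CR^2/h$. If $u$ lies in this subspace, \eqref{approx} gives $\|u\|\le CR^{-1}\|f\|$. Therefore at most $CR^2/h$ singular values of $(K+1-L_h)^{-1}$ exceed $C/R$, and none exceeds $1$. Summing over dyadic values of $R$, we see that the sum of their cubes is at most $C/h$. By Weyl's inequality \cite{Si}, the same bound holds for the moduli of the eigenvalues. \QED

\begin{corollary}\label{tracebound}
Fix $s\ge0$. For all $t\ge2$ and all $\chi\in C_0^\infty((t-1,t+1))$,
\begin{equation}\label{trb}
  h\,\Bigl|\int\chi(\tau)\tr e^{\tau L_h}\d\tau\Bigr| \,\le\,
  C\,e^{st}\|\chi\|_{C^3}+2hN_k(\nu,s)\,e^{K(t+1)}\|\chi\|_{L^\infty}~,
\end{equation}
where $C$ does not depend on $h$, $t$, $\chi$.
\end{corollary}

\proof
For $\tau>0$ the operator $e^{\tau L_h}$ is smoothing, hence of trace class. By Lidskii's theorem \cite{Si} we have $\tr e^{\tau L_h}=\sum_je^{\tau\lambda_j}$, and the series converges absolutely, locally uniformly in $\tau$. If $\Re\lambda_j\le s$, we write
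\[
  e^{\tau\lambda_j} \,=\, (\lambda_j-K-1)^{-3}(\partial_\tau-K-1)^3e^{\tau\lambda_j}~,
\]
integrate by parts, and use Proposition~\ref{count}. The other eigenvalues satisfy $\Re\lambda_j\le K$ and give the last term. \QED

\section{Trace asymptotics}\label{trace}

We now compute the limit of the left-hand side of \eqref{trb} for a fixed test function. Only bounded time intervals are involved in this section.

We use the standard semiclassical quantization $\Op$ on $\T^2$, and the classes $S^m$ of matrix symbols satisfying $|\partial_x^\alpha\partial_\zeta^{\alpha'}w|\le C_{\alpha\alpha'}\langle\zeta\rangle^{m-|\alpha'|}$. The corresponding operators are stable under composition and under conjugation by diffeomorphisms. In both operations, each successive term of the symbol expansion gains a factor $h\langle\zeta\rangle^{-1}$; see \cite[\S9.3 and \S14.2]{Zw}.

Given $(x,\zeta)\in\T^2\times\R^2$, let $(x(t),\xi(t))$ solve \eqref{wkb} with data $(x,(\zeta,1))$. We define the $3\times3$ matrix $w_0(t,x,\zeta)$ by
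\begin{equation}\label{w0}
  \partial_tw_0=g_0w_0~,\qquad w_0|_{t=0}=1~,\qquad
  g_0=b(x(t),\xi(t))-\beta|\xi(t)|^2~.
\end{equation}
Note that $|b|\le K$. We also set $\Phi_tu=u\circ\phi_{-t}$.

\begin{lemma}\label{param}
Fix $0<t_0<t_1$. There exists a symbol $w=w_0+hw_1+\dots+h^4w_4$ such that $e^{tL_h}-\Phi_t\Op(w)$ is $\OO(h^3)$ in trace norm for $t\in[t_0,t_1]$. The $w_j$ are smooth, independent of $h$, and bounded in the Schwartz class with respect to $\zeta$, uniformly in $x$, $\beta$ and $t\in[t_0,t_1]$.
\end{lemma}

\proof
For $t\in[0,t_1]$, the operator $G(t)=\Phi_t^{-1}(L_h+U\cdot\nabla)\Phi_t$ has a symbol with expansion $\sum h^lg_l$, where $g_l\in S^{2-l}$ and $g_0$ is as in \eqref{w0}. For $1\le j\le4$ we solve
\[
  \partial_tw_j \,=\, g_0w_j+\sum_{l+|\alpha|+j'=j,\ j'<j}
  \frac{(-i)^{|\alpha|}}{\alpha!}\,\partial_\zeta^\alpha g_l\,\partial_x^\alpha w_{j'}~,
  \qquad w_j|_{t=0}=0~.
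\]
Since $|\xi(t)|\ge c\langle\zeta\rangle$, the propagator of $g_0$ from $t'$ to $t\ge t'$ is bounded by $Ce^{-c(t-t')\langle\zeta\rangle^2}$. By Duhamel's formula and induction on $j$ and $|\alpha|+|\alpha'|$, we find for $0\le j\le4$
\[
  |\partial_x^\alpha\partial_\zeta^{\alpha'}w_j| \,\le\,
  C\langle\zeta\rangle^{-j-|\alpha'|}\,(1+t\langle\zeta\rangle^2)^{C}\,
  e^{-ct\langle\zeta\rangle^2}~,
\]
where $C$ depends on $\alpha,\alpha'$. Thus $w_j$ is bounded in $S^{-j}$ on $[0,t_1]$, and in the Schwartz class on $[t_0,t_1]$. By the composition formula, $E(t)=(\partial_t-G(t))\Op(w)$ has a symbol bounded in $h^5S^{-3}$. As $(-\Delta_h)^{-3/2}$ has trace norm $\OO(h^{-2})$, the trace norm of $E(t)$ is $\OO(h^3)$. We conclude using the identity
\[
  \Phi_t\Op(w)-e^{tL_h} \,=\, \int_0^te^{(t-t')L_h}\,\Phi_{t'}E(t')\d t'~.
\]
\QED

\medskip
Since $\psi$ is a Morse function, almost every point $x$ lies on a closed streamline. We denote its period by $T(x)$, and we note that $T(x)>\tau_0$ by \eqref{sep}.

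\begin{proposition}\label{traceformula}
Let $\chi\in C_0^\infty((0,\infty))$ and define
\begin{equation}\label{Zdef}
  \langle Z_\beta,\chi\rangle \,=\, \frac1{2\pi}\sum_{n\ge1}\int_{\T^2}\chi(nT(x))
  \int_\R\tr w_0\bigl(nT(x),x,\eta\nabla\psi(x)\bigr)\d\eta\d x~.
\end{equation}
Then $\ h\int\chi(t)\tr e^{tL_h}\d t\to\langle Z_{\beta_0},\chi\rangle\ $ as $h\to0$ and $\beta\to\beta_0>0$.
\end{proposition}

\proof
Let $v(t,x,z)=(2\pi)^{-2}\int e^{iz\cdot\zeta}\tr w(t,x,\zeta)\d\zeta$, and define $v_0$ in the same way from $w_0$ with $\beta=\beta_0$. We lift $\phi_t$ to $\R^2$ and integrate the smooth kernel of $\Phi_t\Op(w)$ over the diagonal. By Lemma~\ref{param},
\[
  h\int\chi(t)\tr e^{tL_h}\d t \,=\, \int_{\T^2}F_h(x)\d x+\OO(h^4)~,
\]
where
\[
  F_h(x) \,=\, \frac1h\sum_{e\in\Gamma}\int\chi(t)\,
  v\Bigl(t,x,\frac{x+e-\phi_tx}{h}\Bigr)\d t~.
\]
As $|v|\le C\langle z\rangle^{-3}$, the sum over $e$ of the integrands is bounded by $C\langle\dist(x,\phi_tx)/h\rangle^{-3}$.

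We cover the support of $\chi$ by finitely many closed intervals of length $\tau_0$. On each of them, let $t'$ be a time at which $\dist(x,\phi_tx)$ is minimal. By \eqref{sep},
\[
  2\dist(x,\phi_tx) \,\ge\, \dist(\phi_tx,\phi_{t'}x) \,\ge\, c\,|U(x)|\,|t-t'|~.
\]
Hence $|F_h(x)|\le C/|U(x)|$, and it suffices to compute the pointwise limit of $F_h$.

Let $x$ lie on a closed streamline of period $T$. The times outside a neighborhood of $T\Z$ contribute $\OO(h^2)$ to $F_h(x)$. Near $nT$ only one element $e\in\Gamma$ matters, and for $t=nT+h\tau$ we have $(x+e-\phi_tx)/h\to-\tau U(x)$. By dominated convergence,
\[
  F_h(x) \,\longrightarrow\, \sum_{n\ge1}\chi(nT)\int_\R v_0(nT,x,-\tau U(x))\d\tau~.
\]
The vectors $U$ and $\nabla\psi$ are orthogonal and have the same length. By Fourier inversion, the last integral is therefore equal to $(2\pi)^{-1}\int\tr w_0(nT,x,\eta\nabla\psi(x))\d\eta$. \QED

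\section{Estimates along streamlines}\label{streamlines}

In this section $\beta>0$ is fixed. We call {\em separatrix} a connected component of a level set of $\psi$ which contains a saddle point. After removing the centers and the separatrices from $\T^2$, we are left with finitely many annuli foliated by closed streamlines. Each end of an annulus is a center or lies in a separatrix. The two ends cannot both be centers, because $\T^2$ is not a sphere.

On each annulus we choose a smooth parameter $r=r(\psi)$ with $\D r/\D\psi\ne0$. Up to a sign and an additive constant, we take $r=|\psi-\psi_0|^{1/2}$ near a center and $r=-\log|\psi-\psi_0|$ near a separatrix, where $\psi_0$ is the critical value. The set of all cycles is then identified with a finite disjoint union $J$ of lines and closed half-lines, whose endpoints are the centers. A prime denotes a derivative with respect to $r$.

Near a center we can use Morse coordinates $y=r(\cos\vartheta,\sin\vartheta)$, in which $\psi=\psi_0\pm|y|^2$ and $\D x=m(y)\d y$ with $m$ smooth and positive. The time element along a streamline is $\frac12m(y)\d\vartheta$. Hence $T$ extends to a smooth even function of $r$, and the critical cycles are exactly the zeros of $T'$ in $J$. Moreover, $\nabla r$ is a smooth nonvanishing function of $(r,\vartheta)$ up to $r=0$. The admissible wave vectors on any cycle are thus $\xi=(\kappa\nabla r,1)$ with $\kappa\in\R$, up to a time shift in the case of a center. It follows that the function
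\begin{equation}\label{sigmark}
  \sigma(r,\kappa) \,=\, \frac1T\Bigl(\log\rho-\beta\int_0^T|\xi|^2\d t\Bigr)
\end{equation}
is continuous on $J\times\R$, and that $\sigma(r,\kappa)\le K-c\kappa^2$ locally uniformly in $r$. Its maximum over $\kappa$, which is the rate \eqref{sigmadef}, is therefore attained and depends continuously on $r$.

Since $\D x=|\D\psi|\d t$ and $|\D\psi|\d\eta=\D r\d\kappa$, formula \eqref{Zdef} becomes
\begin{equation}\label{Zr}
  \langle Z_\beta,\chi\rangle \,=\, \sum_{n\ge1}\int_J\chi(nT(r))\,d_n(r)\d r~,
\end{equation}
where
\begin{equation}\label{dn}
  d_n(r) \,=\, \frac{T}{2\pi}\int_\R(1+\tr M^n)\,
  \exp\Bigl(-n\beta\int_0^T|\xi|^2\d t\Bigr)\d\kappa~.
\end{equation}

We need the following classical property of the period, which is checked in Appendix~\ref{appendix}.

\begin{lemma}\label{period}
At each infinite end of $J$, we have $T\to\infty$, and $|T'|$ tends to a positive limit.
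\end{lemma}

By Hypothesis~\ref{hyp}-ii) the zeros of $T'$ are isolated, so there are only finitely many critical cycles. Lemma~\ref{period} also shows that $T$ is not constant on any annulus. If $\psi$ is an analytic Morse function, $T$ is analytic in the variables used in Hypothesis~\ref{hyp}, and condition ii) is therefore automatic.

The important point in the next estimate is that the exponential rate does not depend on the number of derivatives, even near a separatrix.

\begin{lemma}\label{tame}
Let $I\subset J$ be a closed set containing no center. For all $j\ge0$, $n\ge1$ and $r\in I$,
\begin{equation}\label{tamebd}
  |T^{(j)}(r)|\le C_j\,T~,\qquad
  |d_n^{(j)}(r)|\le C_j\,(nT)^{j+1}e^{KnT}~.
\end{equation}
\end{lemma}

\proof
We may assume that $I$ is a compact interval or a small neighborhood of an infinite end. In both cases there is a smooth vector field $X$ on $\T^2$ such that $X\cdot\nabla r=1$ near each streamline of $I$. This is clear in the compact case. In the other case we can suppose that $r=-\log|\psi-\psi_0|$, and we need $X\cdot\nabla\psi=-(\psi-\psi_0)$ near the separatrix. We take $X=-\frac12y\cdot\partial_y$ in Morse coordinates near each saddle and $X=-(\psi-\psi_0)\nabla\psi/|\nabla\psi|^2$ elsewhere, and we glue these fields with a partition of unity.

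Let $\Theta_v$ be the flow of $X$. Fix $r\in I$, and let $x(t)$ be the corresponding trajectory of $U$. For small $v$, the curve $t\mapsto\Theta_v(x(t))$ describes the streamline $r+v$. Since $\D x=|\psi'(r)|\d r\d t$, the time element along this curve is $q\d t$, where
\[
  q \,=\, \frac{\psi'(r)}{\psi'(r+v)}\,\det D\Theta_v(x(t))~.
\]
All derivatives of $q$ and of $\Theta_v(x(t))$ with respect to $v$ are bounded at $v=0$, uniformly in $t$ and in $r\in I$. As $T(r+v)=\int_0^{T(r)}q\d t$, the first estimate follows.

Returning to the variable $\eta$, we have $d_n=(2\pi)^{-1}T|\psi'|\int\tr W\d\eta$. On the streamline $r+v$, the matrix $W$ is the value at time $nT(r)$ of the fundamental solution of
\[
  \dot W \,=\, q\,(b-\beta|\xi|^2)\,W~,
\]
where $b$ and $\xi=(\eta\nabla\psi,1)$ are evaluated at $\Theta_v(x(t))$. At $v=0$, the derivative of order $l\ge1$ of this coefficient is bounded by $C_l\langle\eta\rangle^{3l}$. The propagator from $t'$ to $t$ is bounded by $\exp\bigl(K(t-t')-\beta\int_{t'}^t|\xi|^2\bigr)$. Applying Duhamel's formula at most $j$ times, we obtain at $v=0$
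\[
  |\partial_v^jW| \,\le\, C_j\,\langle\eta\rangle^{3j}(nT)^j
  \exp\Bigl(KnT-n\beta\eta^2\int_0^T|\nabla\psi|^2\d t\Bigr)~.
\]
The last integral is the integral of $|\nabla\psi|$ with respect to arclength. It has a positive limit at a separatrix, hence it is bounded from below on $I$. Since all derivatives of $\psi'$ are bounded on $I$, integration in $\eta$ gives the second estimate. \QED

\begin{corollary}\label{regular}
Let $\theta\in C_0^\infty(J)$ be equal to $1$ near all critical cycles, and let $Z^{\rm reg}$ be defined by \eqref{Zr} with $d_n$ replaced by $(1-\theta)d_n$. Then $Z^{\rm reg}$ has a smooth density $z$, and for every $N\ge0$
\begin{equation}\label{zbd}
  |z^{(N)}(\tau)| \,\le\, C_N\,e^{(K+1)\tau}~,\qquad\tau\ge1~.
\end{equation}
\end{corollary}

\proof
The critical cycles divide $J$ into finitely many intervals on which $T$ is strictly monotone. By Lemma~\ref{period} we have $|T'|\ge c$ on the support of $1-\theta$. Each interval and each $n\le\tau/\tau_0$ contribute to $z(\tau)$ the smooth function $(1-\theta)d_n/(n|T'|)$, evaluated at $r=T^{-1}(\tau/n)$ and extended by zero. By \eqref{tamebd} and the chain rule, its derivative of order $N$ is bounded by $e^{K\tau}$ times a polynomial in $\tau$. \QED

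\section{Spectral lower bounds}\label{lower}

It remains to show that the critical cycles make $Z_\beta$ large, in spite of possible cancellations.

\begin{proposition}\label{spike}
Fix $\beta>0$, let $\sigma$ be the maximum of $\sigma_\beta(\gamma)$ over all critical cycles, and assume that $0\le s<\sigma$. There exist a sequence of times $t\to\infty$ and functions $\chi_t\in C_0^\infty((t-1,t+1))$ such that
\[
  \frac{|\langle Z_\beta,\chi_t\rangle|}{e^{st}\,\|\chi_t\|_{C^3}} \,\longrightarrow\, \infty~.
\]
\end{proposition}

\proof
Let $r_1,\dots,r_P$ be the critical cycles and $T_1,\dots,T_P$ their periods. We number them so that $\sigma=\sigma(r_1,\kappa_1)$ for some $\kappa_1\in\R$, and we set $\delta=(\sigma-s)/16$. The constants below may depend on $\delta$, but not on $t$.

\medskip\noindent{\bf a)} {\em Localization.}
We choose disjoint compact neighborhoods $I_l$ of $r_l$ in $J$, which are intervals so small that
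\begin{equation}\label{Il}
  \sigma(r,\kappa)\le\sigma+\frac\delta4\quad\hbox{and}\quad
  |T'(r)|\ge|T(r)-T_l|~,\qquad r\in I_l~,\quad\kappa\in\R~.
\end{equation}
The second condition can be met because $T-T_l$ vanishes to finite order at $r_l$. In particular $T$ is monotone on each side of $r_l$ in $I_l$. Let $\theta\in C_0^\infty(J,[0,1])$ be supported in the union of the $I_l$ and equal to $1$ near each $r_l$. We write $Z_\beta=Z^{\rm cr}+Z^{\rm reg}$, where $Z^{\rm reg}$ is as in Corollary~\ref{regular}.

Since $M$ is real and $\det M=1$, we have $|1+\tr M^n|\le3\rho^n$ for all $n$, and $1+\tr M^n\ge\rho^n-2$ for even $n$. We insert these bounds in \eqref{dn}, and we use \eqref{Il} together with $\sigma(r,\kappa)\le K-c\kappa^2$. On the support of $\theta$, this gives
\begin{align}\label{dupper}
  |d_n(r)| \,&\le\, C\int_\R e^{nT\sigma(r,\kappa)}\d\kappa \,\le\, C\,e^{(\sigma+\delta/4)nT}
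  &&\hbox{for all }n~,\\ \label{dlower}
  d_n(r) \,&\ge\, c\int_\R e^{nT\sigma(r,\kappa)}\d\kappa-C
  &&\hbox{for even }n~.
\end{align}

\medskip\noindent{\bf b)} {\em Choice of the times and of the test functions.}
By Dirichlet's approximation theorem, there are arbitrarily large integers $p$ such that all the numbers $pT_1/T_l$ lie within $1/4$ of an integer. For such a $p$ we set $t=2pT_1$. Then
\begin{equation}\label{odd}
  |t-nT_l| \,\ge\, T_l/2~,\qquad\hbox{for all }l\hbox{ and all odd }n~.
\end{equation}
Fix an integer $N>(K+1)/\delta$. Let $g,G\in C_0^\infty((-1,1))$ be such that $0\le g\le1$, $g=1$ on $[-\frac12,\frac12]$, $\int G=1$, and $\int\tau^jG(\tau)\d\tau=0$ for $1\le j<N$. With $\epsilon=e^{-\delta t}$ and $G_\epsilon=\epsilon^{-1}G(\cdot/\epsilon)$, we define
\[
  \chi^1(\tau)=g\Bigl(\frac{\tau-t}{\epsilon^4}\Bigr)~,\qquad
  \chi^2=G_\epsilon*\chi^1~,\qquad \chi_t=\chi^1-\chi^2~.
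\]
For large $t$ these functions are supported in $(t-1,t+1)$, so that only indices $n\le Ct$ contribute to \eqref{Zr}. Moreover,
\begin{equation}\label{chibd}
  \|\chi^2\|_{L^\infty}\le C\epsilon^3~,\qquad\|\chi_t\|_{C^3}\le C\epsilon^{-12}~.
\end{equation}

\medskip\noindent{\bf c)} {\em The error terms.}
By Taylor's formula, the moment conditions on $G$, and \eqref{zbd},
\begin{equation}\label{e1}
  |\langle Z^{\rm reg},\chi_t\rangle| \,\le\,
  C\epsilon^N\sup_{|\tau-t|\le1}|z^{(N)}(\tau)| \,\le\, C~.
\end{equation}
Next, \eqref{dupper} and \eqref{chibd} imply
\begin{equation}\label{e2}
  |\langle Z^{\rm cr},\chi^2\rangle| \,\le\, Ct\,\epsilon^3e^{(\sigma+\delta/4)t}
  \,=\, Ct\,e^{(\sigma-11\delta/4)t}~.
\end{equation}
We now consider the terms with odd $n$ in $\langle Z^{\rm cr},\chi^1\rangle$. If $r\in I_l$ and $|nT(r)-t|\le\epsilon^4$, then by \eqref{Il} and \eqref{odd}
\[
  n|T'(r)| \,\ge\, |nT(r)-nT_l| \,\ge\, T_l/2-\epsilon^4 \,\ge\, T_l/4~.
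\]
As $T$ is monotone on each side of $r_l$, the set of such $r$ has measure at most $C\epsilon^4$. By \eqref{dupper}, the sum of the odd terms is thus bounded in absolute value by
\begin{equation}\label{e3}
  Ct\,\epsilon^4e^{(\sigma+\delta/4)t} \,=\, Ct\,e^{(\sigma-15\delta/4)t}~.
\end{equation}

\medskip\noindent{\bf d)} {\em The main term.}
By \eqref{dlower}, each term with even $n$ in $\langle Z^{\rm cr},\chi^1\rangle$ is at least $-C$. For $n=2p$ we have a much better bound. Since $T'(r_1)=0$, we have $|2pT(r)-t|\le Ct|r-r_1|^2$ near $r_1$. Hence $\theta(r)\chi^1(2pT(r))=1$ for all $r\in J$ with $|r-r_1|\le c\,\epsilon^2t^{-1/2}$. Furthermore, $\sigma(r,\kappa)\ge\sigma-\delta/4$ in a fixed neighborhood of $(r_1,\kappa_1)$. The sum of the even terms is therefore at least
\begin{equation}\label{mainterm}
  c\,\epsilon^2t^{-1/2}e^{(\sigma-\delta/4)t}-Ct
  \,=\, c\,t^{-1/2}e^{(\sigma-9\delta/4)t}-Ct~.
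\end{equation}
For large $t$ this dominates \eqref{e1}, \eqref{e2} and \eqref{e3}, and we obtain $\langle Z_\beta,\chi_t\rangle\ge e^{(\sigma-3\delta)t}$. On the other hand, \eqref{chibd} gives
\[
  e^{st}\|\chi_t\|_{C^3} \,\le\, Ce^{(s+12\delta)t} \,=\, Ce^{(\sigma-4\delta)t}~,
\]
and the result follows. \QED

\bigskip\noindent{\bf Proof of Theorem~\ref{thm2}:}
Suppose that $hN_k(\nu,s)\to0$ along a sequence for which $h=1/k\to0$ and $\nu k^2\to\beta_0$. We fix $t\ge2$ and $\chi\in C_0^\infty((t-1,t+1))$, and we pass to the limit in \eqref{trb} using Proposition~\ref{traceformula}. This gives
\[
  |\langle Z_{\beta_0},\chi\rangle| \,\le\, C\,e^{st}\|\chi\|_{C^3}~,
\]
with a constant independent of $t$ and $\chi$. This contradicts Proposition~\ref{spike}. \QED

\bigskip\noindent{\bf Proof of Theorem~\ref{thm1}:}
By Lemma~\ref{bayly} we have $\sigma_0(\gamma)>0$. Given $s\in(0,\sigma_0(\gamma))$, there is an admissible wave vector at $\gamma$ for which $T^{-1}\log\rho>s$. Hence there exists $\beta_1>0$ such that $\sigma_\beta(\gamma)>s$ for all $\beta\le\beta_1$. By Theorem~\ref{thm2} and the compactness of the interval $[\beta_1/4,\beta_1]$, we can find $c,k_0>0$ such that
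\[
  N_k(\nu,s) \,\ge\, ck~,\qquad\hbox{whenever }k\ge k_0\ \hbox{ and }\
  \beta_1/4\le\nu k^2\le\beta_1~.
\]
If $\nu$ is small, at least $c\nu^{-1/2}$ wave numbers $k\in(2\pi/\ell)\Z$ satisfy these conditions, and each of them is larger than $c\nu^{-1/2}$. Summing over $k$, we obtain \eqref{main}. \QED

\bigskip
To conclude, we compare Theorem~\ref{thm2} with the upper bound given by wave packets. Let
\[
  \Psi_\beta \,=\, \inf_{t>0}\ \frac1t\log\sup_{x,\zeta}|w_0(t,x,\zeta)|~.
\]
For fixed $t$, Lemma~\ref{param} implies that $\|e^{tL_h}\|\le\sup|w_0(t)|+o(1)$ as $h\to0$. The spectral radius is bounded by the norm. Hence, as $k\to\infty$ and $\nu k^2\to\beta$, we have
\[
  \sigma_\beta(\gamma) \,\le\, \liminf\Sigma_k(\nu) \,\le\, \limsup\Sigma_k(\nu) \,\le\, \Psi_\beta
\]
for every critical cycle $\gamma$ with $\sigma_\beta(\gamma)>0$. The limit of the spectral bound is thus determined exactly when the largest short-wave growth rate is positive and is attained on a critical cycle. If it is attained only on a noncritical streamline or at a saddle point, we do not know the limit, and the example of \cite{GGN} suggests that it can be strictly smaller than $\Psi_\beta$. Theorem~\ref{thm1} does not cover flows whose centers are all circular, such as the square Taylor-Green vortex, and we have not treated domains with boundaries or the whole space.

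\appendix
\section{Appendix}\label{appendix}

\noindent{\bf Proof of Lemma~\ref{bayly}.}
After an orthogonal change of the horizontal coordinates and a rescaling of time, the horizontal block of $A$ at the center is
\[
  \begin{pmatrix}0&-E\\ 1/E&0\end{pmatrix}~,\qquad E>1~,
\]
and $T=2\pi$. For $\kappa>0$ we consider the admissible wave vector $\xi=(\zeta,1)$ with $\zeta=\kappa(\cos t,E\sin t)$, and we set $m=|\zeta|^2$. This function is $\pi$-periodic, symmetric about $t=\pi/2$, and satisfies $\dot m>0$ on $(0,\pi/2)$.

Let $a=(\bar a,a_3)$ be a solution of the amplitude equation with $\xi\cdot a=0$. We introduce $p=\zeta\cdot\bar a=-a_3$ and $q=\zeta^\perp\cdot\bar a$, where $\zeta^\perp=(-\zeta_2,\zeta_1)$, so that $\bar a=(p\zeta+q\zeta^\perp)/m$. Using the relations $\zeta\cdot A\zeta=-\dot m/2$ and $\zeta\cdot A\zeta^\perp=-\kappa^2E$, we deduce from \eqref{wkb} that
\[
  \dot p=\frac{\dot m\,p+2\kappa^2E\,q}{m(1+m)}~,\qquad
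  \dot q=-\Bigl(E+\frac1E\Bigr)p~.
\]
With $P=(1+m)p/m$, this system becomes
\begin{equation}\label{hill}
  \dot q=-\alpha_1P~,\qquad\dot P=\alpha_2\,q~,\qquad
  \alpha_1=\Bigl(E+\frac1E\Bigr)\frac{m}{1+m}~,\qquad
  \alpha_2=\frac{2\kappa^2E}{m^2}~.
\end{equation}
Let $\Omega=(\alpha_1\alpha_2)^{1/2}$ and $Y=(\alpha_1/\alpha_2)^{1/2}$. As $Y^2$ is proportional to $m^3/(1+m)$, we have $\dot Y>0$ on $(0,\pi/2)$. The polar angle $\vartheta$ of the vector $(q,YP)$ satisfies
\begin{equation}\label{prufer}
  \dot\vartheta \,=\, \Omega+\frac{\dot Y}{2Y}\,\sin2\vartheta~,\qquad
  \Omega^2 \,=\, \frac{2(E^2+1)}{(\cos^2t+E^2\sin^2t)(1+m)}~\cdotp
\end{equation}
Uniformly in $t$, the function $\Omega$ tends to $0$ as $\kappa\to\infty$, and to a limit larger than $1$ as $\kappa\to0$. We can thus choose $\kappa$ so that $\int_0^{\pi/2}\Omega\d t=\pi/2$.

Let $\vartheta_1<\vartheta_2$ be the solutions of \eqref{prufer} starting from $0$ and from $\pi/2$. Solutions cross the multiples of $\pi/2$ only upwards. For $0<t<\pi/2$, we have $\dot\vartheta>\Omega$ when $0<\vartheta<\pi/2$, and $\dot\vartheta<\Omega$ when $\pi/2<\vartheta<\pi$. It follows that
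\[
  \pi/2 \,<\, \vartheta_1(\pi/2) \,<\, \vartheta_2(\pi/2) \,<\, \pi~.
\]
Let $F=(F_{ij})$ be the fundamental matrix of \eqref{hill} at time $\pi/2$, in the variables $(q,P)$. Both its columns lie in the open second quadrant, so that $F_{11}<0<F_{22}$. Moreover $\det F=1$.

By the symmetry of $m$, the fundamental matrix at time $\pi$ is $DF^{-1}DF$, where $D={\rm diag}(1,-1)$. Its trace is
\[
  2(F_{11}F_{22}+F_{12}F_{21}) \,=\, 4F_{11}F_{22}-2 \,<\, -2~.
\]
The monodromy $M$ is conjugate to the square of this matrix, hence $\rho>1$. \QED

\bigskip\noindent{\bf Proof of Lemma~\ref{period}.}
Let $e=|\psi-\psi_0|$, so that $\partial_r=\pm e\,\partial_e$. Near each saddle of the separatrix we use coordinates on a box $|y_1|,|y_2|\le y_0$ in which $\psi-\psi_0=\pm y_1y_2$ and $\D x=m(y)\d y$, with $m$ smooth and positive. As $e\to0$, the streamline makes a fixed positive number of passages through these boxes. The time spent outside the boxes is a smooth function of $e$ up to $e=0$, so its contribution to $e\,\partial_eT$ tends to zero. After changing the signs of the coordinates if necessary, the duration of one passage is
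\[
  \tau(e) \,=\, \int_{e/y_0}^{y_0}m(y,e/y)\,\frac{\D y}{y}~\cdotp
\]
Differentiating, and taking $v=e/y$ as the variable of integration, we find
\[
  -e\,\partial_e\tau \,=\, m(e/y_0,y_0)-\int_{e/y_0}^{y_0}\partial_2m(e/v,v)\d v
  \ \xrightarrow[e\to0]{}\ m(0,0)>0~.
\]
Thus $-e\,\partial_eT$ has a positive limit, and $T\to\infty$. \QED

\end{document}
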